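\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\numberwithin{equation}{section}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\def\AA{\mathbb A}\def\CC{\mathbb C}\def\PP{\mathbb P}\def\WW{\mathbb W}\def\Gm{\mathbb G_m}
\def\cA{\mathcal A}\def\cC{\mathcal C}\def\cD{\mathcal D}\def\cE{\mathcal E}\def\cF{\mathcal F}
\def\cG{\mathcal G}\def\cK{\mathcal K}\def\cL{\mathcal L}\def\cM{\mathcal M}\def\cO{\mathcal O}
\def\cR{\mathcal R}\def\cT{\mathcal T}\def\cU{\mathcal U}\def\cV{\mathcal V}\def\sH{\mathsf H}
\def\frc{\mathfrak c}\def\frg{\mathfrak g}\def\frt{\mathfrak t}
\def\dG{\widehat G}\def\dT{\widehat T}\def\dB{\widehat B}\def\dN{\widehat N}\def\dM{\widehat{\mathcal M}}
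\def\dg{\widehat{\mathfrak g}}\def\dt{\widehat{\mathfrak t}}\def\db{\widehat{\mathfrak b}}\def\dn{\widehat{\mathfrak n}}
\def\Bun{\mathrm{Bun}}\def\Loc{\mathrm{Loc}}\def\QCoh{\mathrm{QCoh}}\def\sm{\mathrm{sm}}
\DeclareMathOperator{\ind}{ind}\DeclareMathOperator{\res}{res}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\Ch}{Ch}\DeclareMathOperator{\Spec}{Spec}
\def\ot{\otimes}\def\l{\lambda}\def\s{\sigma}\def\a{\alpha}\def\b{\beta}\def\h{\hbar}
\def\ux{\underline x}\def\um{\underline\mu}
\newcommand{\tl}[1]{[\![#1]\!]}\newcommand{\lr}[1]{(\!(#1)\!)}

\title{Opers and the geometric Langlands equivalence with generic wild ramification}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 14D24, 22E57; Secondary: 14F10}
\keywords{Langlands correspondence, irregular connections, opers, Hitchin fibration}

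\begin{document}

\begin{abstract}
We prove the de Rham geometric Langlands equivalence for simple simply connected groups and connections with poles of arbitrary order, whose formal types are unramified, regular semisimple and generic. The proof descends the Beilinson--Drinfeld eigensheaves from opers with apparent singularities to the moduli stack of connections.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Ramified local systems and automorphic data}
An automorphic datum for a group $G$ consists of level groups at finitely many points of a curve, together with characters of these groups. Sheaves transforming according to such a datum should be classified by $\dG$-local systems with matching local behavior. When both sides have dimension zero, this principle produces rigid local systems (\cite{HNY}, \cite{Yu}, \cite{JY}).

In the work of Jakob and Yun \cite{JY}, an additive character and a generic multiplicative character force all automorphic sheaves to be clean. The semisimple ones then fall into blocks indexed by local systems $\s$, and each block is a module over $\mathrm{Rep}(\Aut\s)$. The construction does not say which local systems occur, nor what these modules are.

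This paper answers both questions for $D$-modules, when the characters are generic and regular semisimple. No rigidity is assumed, and the answer is an equivalence of categories.

\subsection{Generic formal types}
Let $G$ be a simple simply connected complex group of rank $r$, with maximal torus $T$, Borel subgroup $B$, Weyl group $W$ and dual group $\dG$. Let $X$ be a smooth connected projective complex curve of genus $g$, and let $D=\sum m_xx$ be a nonzero effective divisor. Put
\[L=\omega_X(D),\qquad \ell=\dim G/B,\qquad n=\ell\deg L+r(g-1).\]
Write $G_D,B_D,T_D$ for the groups of maps from $D$ to $G,B,T$. A \emph{formal type} is an element $\l=(\l_x)$ of $\dt\ot L|_D=\frt_D^*$.

\begin{defn}\label{d:gen}
The formal type $\l$ is \emph{generic} if the following hold.
\begin{enumerate}
\item If $m_x\ge2$, the leading coefficient of $\l_x$ is regular. If $m_x=1$, then $\res\l_x$ has trivial stabilizer in $X_*(\dT)\rtimes W$.
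\item For every proper Levi subgroup of $G$ containing $T$ and all $w_x\in W$, the sum $\sum_xw_x\res\l_x$ is non-integral on some central cocharacter of that subgroup.
\end{enumerate}
\end{defn}

Condition (2) is the counterpart of the condition on the multiplicative character in \cite[\S6]{JY}.

Let $\Bun_G(D)$ be the stack of $G$-bundles trivialized along $D$. Let $\cD(\l)$ be the DG category of $(B_D,\l)$-equivariant $D$-modules on it. Let $\Loc(\l)$ be the stack of $\dG$-connections with poles bounded by $D$ whose polar part is locally conjugate to $\l$. For generic $\l$ it is a smooth Deligne--Mumford stack of dimension $2n$.

\subsection{The equivalence}
We assume throughout that
\begin{equation}\label{hyp}
g+\deg D\ge3\quad\text{and}\quad n>0.
\end{equation}
Given the first inequality, the second excludes only $\mathrm{SL}_2$ with $g=0$ and $\deg D=3$.

\begin{theorem}\label{th:main}
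Let $\l$ be generic. There is a family $\cK$ of coherent $(B_D,\l)$-equivariant $D$-modules, flat over $\Loc(\l)$, with the following properties.
\begin{enumerate}
\item The functor
\[\QCoh(\Loc(\l))\to\cD(\l),\qquad \cF\mapsto R\Gamma(\Loc(\l),\cK\ot\cF)\]
is an equivalence of DG categories.
\item $\cK$ is a Hecke eigensheaf over $X-D$, whose eigenvalue is the universal connection.
\end{enumerate}
\end{theorem}

For $\s\in\Loc(\l)(\CC)$, write $\cK_\s=\bigoplus_\tau\tau\ot\cK_{\s,\tau}$, where $\tau$ runs over the irreducible representations of the finite group $\Aut\s$.

\begin{cor}\label{c:main}
Every $\s\in\Loc(\l)(\CC)$ is a Hecke eigenvalue. The modules $\cK_{\s,\tau}$ are nonzero, pairwise non-isomorphic, and have only scalar endomorphisms. Every coherent $D$-module in $\cD(\l)$ which is a Hecke eigensheaf with eigenvalue $\s$ is an iterated extension of them.
\end{cor}

Thus the block of $\s$ is $\mathrm{Rep}(\Aut\s)$ itself, with multiplicity one.

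\subsection{Earlier work}
The unramified equivalence is a theorem of Gaitsgory, Raskin and their collaborators \cite{GR}; we do not use it. Ramified versions were proposed in \cite{Fr} and \cite{Wi}; see also \cite{BBMY}. The closest precedents for Theorem \ref{th:main} are the equivalences of Arinkin \cite{Ar01} and Arinkin--Fedorov \cite{AF}, for rank two connections on $\PP^1$ with $\deg D=4$. For general groups, eigensheaves with level structure are built from opers in \cite{FFT}, \cite{Zh} and \cite{Fa}, following Beilinson and Drinfeld \cite{BD}. A local step towards the tame equivalence is taken in \cite{Na}.

\subsection{The method}
An oper with apparent singularities gives an eigensheaf. We show that this sheaf depends only on the underlying connection, and that the resulting kernel is an equivalence.

In \S\ref{s:fin} we prove that the relevant $\Ext$ groups are coherent. The key point is that no module has unstable characteristic variety; its proof adapts an idea of McGerty and Nevins \cite{MN}. In \S\ref{s:cover} we show that opers give a smooth cover of $\Loc(\l)$, by an argument modeled on the smoothing of combs of rational curves. In \S\ref{s:lim} we degenerate pairs of opers with the same connection to a smooth Hitchin fiber. There multiplicity one follows from the duality of Prym varieties and a theorem of Feigin, Frenkel and Rybnikov. In \S\ref{s:eq} we pass from generic points to all points using the Cohen--Macaulay property, in the manner of \cite{BM} and \cite{Ar13}.

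\subsection{Questions for further study}
\begin{enumerate}
\item Extend the theorem to fractional slopes and parahoric level, so as to include the euphotic data of \cite{JY}. These are not covered here.
\item Prove an $\ell$-adic analogue of Corollary \ref{c:main}.
\end{enumerate}

\subsection{Notation and preliminaries}
Let $\frc=\frg^*/\!/G=\dg/\!/\dG$, with quotient map $\chi=(\chi_j)$ of degrees $d_j$. Let $\dg=\bigoplus\dg_j$ be the principal grading. Let $\dN,\dN^-$ be the standard maximal unipotent subgroups, and $f_\a\in\dg_{-1}$ the root vector of $-\a$ for a simple root $\a$. The letter $t$ denotes a local coordinate. We fix the sign in the Feigin--Frenkel isomorphism so that $\l$, rather than $-\l$, appears on the spectral side.

We use the acyclicity lemma in the following form. On a regular scheme, a perfect complex of Tor-amplitude $[-b,0]$ supported in codimension at least $b$ is zero or a Cohen--Macaulay sheaf of codimension $b$.

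\section{Connections and Higgs bundles}

This section collects the geometry of the spectral side and of the two Hitchin fibrations.

\subsection{Connections}
Let $\frc_D$ be the space of sections of $\bigoplus L^{d_j}$ over $D$. Let $\cL_\h$ be the stack of $\dG$-bundles with an $\h$-connection with poles bounded by $D$, for variable $\h$. Applying $\chi$ to the polar part gives a map $\cL_\h\to\frc_D\times\AA^1$.

Call a point $(c,\h)$ of the scheme $\frc_D\times\AA^1$ \emph{good} in two cases: if $\h\ne0$ and $c=\chi(\h\l')$ with $\l'$ generic over an extension field, or if it is the generic point of the divisor $\h=0$. A noetherian scheme over $\frc_D\times\AA^1$ is \emph{good} if all its points map to good points. The non-generic types form a countable union of closed sets, so the local scheme of a good point is good.

Let $\Lambda$ be the local scheme of $\frc_D$ at $\chi(\l)$, placed at $\h=1$. Let $\cL$ be the restriction of $\cL_\h$ to $\Lambda$. Its closed fiber is $\Loc(\l)$.

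\begin{lemma}\label{l:L}
Over a good base, $\cL_\h$ is a Deligne--Mumford stack of finite type with finite diagonal, smooth of relative dimension $2n$. Its points are irreducible, and those with nontrivial automorphisms have codimension at least $2$. Two geometric points of a fiber of $\cL$ which are isomorphic over a dense open subset of $X$ are isomorphic.
\end{lemma}
\begin{proof}
Given a horizontal reduction to a proper parabolic, each character of the parabolic gives a line bundle whose residues add up to an integral multiple of $\h$. This is impossible over a good point. Hence there are no infinitesimal automorphisms, and the Harder--Narasimhan slopes of the bundle have gaps at most $\deg L$. By Serre duality, deformations relative to the polar part are unobstructed. Riemann--Roch gives the dimension. It also shows that the locus where an automorphism $s\ne1$ deforms has codimension $\deg L\cdot\dim(\dg/\dg^s)\ge2$.

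Consider two families over a discrete valuation ring with uniformizer $\varpi$, and an isomorphism of their generic fibers. At the generic point of the special fiber of the curve it has the form $\varpi^\mu$ in suitable frames. Both connection matrices are integral, so the special fiber preserves the parabolic defined by $\mu$. Thus $\mu=0$ and the isomorphism extends. The diagonal is therefore proper and affine.

Finally, at $x\in D$ a point of $\cL$ is formally $d+\l'_x$. By Definition \ref{d:gen}(1), its automorphisms over the punctured disc are constants in $\dT$. So generic isomorphisms extend over $X$.
\end{proof}

\subsection{The Hitchin fibration}
Let $\cM$ and $\dM$ be the stacks of $L$-valued Higgs bundles for $G$ and $\dG$. Both map to $\cA=\bigoplus H^0(X,L^{d_j})$, and $\dM$ is the fiber of $\cL_\h$ at $\h=0$. The map $\cA\to\frc_D$ is onto, with kernel of dimension $n$. By \eqref{hyp}, sections of $L^{d_j}$ separate $1$-jets, so the generic cameral curve is smooth.

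\begin{lemma}\label{l:H}
\begin{enumerate}
\item $\cM$ and $\dM$ have the expected dimension, and are flat over $\cA$ of relative dimension $n$.
\item If $a\in\cA$ has codimension at most $1$, then $\cM_a$ is geometrically irreducible and generically reduced, and its Higgs fields are regular at every $x\in D$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) We follow \cite{Gi}. A nilpotent Higgs field takes values in the nilradical of some Borel reduction. Restricting this reduction to $D$, we get a covector on the $n$-dimensional stack $\Bun_G(D)/B_D$ which is conormal to $\Bun_B$. Such covectors form a countable union of isotropic substacks. So the nilpotent cone has dimension at most $n$, and by scaling so has every fiber. The expected dimension is $\deg L\cdot\dim G=n+\dim\cA$, so the stack is a local complete intersection, flat over $\cA$.

(2) The discriminant of $a$ vanishes to order at least $2$ at a given point only in codimension $2$. This gives the regularity, and shows that $a$ is generically regular semisimple. By \cite[\S\S4.3, 4.16]{Ng}, the regular locus is dense in $\cM_a$ and is a torsor under a smooth Picard stack. Since $G$ is simply connected, this stack is connected unless $a$ comes from a proper endoscopic group \cite[\S\S4.10, 6.3]{Ng}. (These facts do not need a square root of $L$.) If that group has $\ell'$ positive roots, its Hitchin base has dimension $\dim\cA-(\ell-\ell')\deg L$. By \eqref{hyp}, $(\ell-\ell')\deg L\ge2$.
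\end{proof}

\subsection{Stability}\label{ss:stab}
Let $\Theta$ be the anticanonical bundle of $\Bun_G$. For a representation $E$ of $G$, let $E_x$ be the associated vector bundle on $\Bun_G$ at $x\in X$. Fix a point $o\in X$.

We recall that the Harder--Narasimhan stratification of $\cM$ is a $\Theta$-stratification in the sense of Halpern-Leistner. The semistable stack $\cM^{ss}$ has a good moduli space, projective over $\cA$, to which a power of $\Theta$ descends as an ample bundle (\cite{HL16}, \cite{Sc}). This space is flat over $\cA$ by Lemma \ref{l:H}(1), so its fibers have dimension $n$.

Choose a large coweight $\theta$ with $\a(\theta)\ge\deg L$ for all simple roots $\a$. Let $\Bun^\circ\subset\Bun_G$ be the quasi-compact open substack of bundles of Harder--Narasimhan type $\nu\le\theta$. Its preimage $\cM^\circ\subset\cM$ is the union of the strata of type $\le\theta$. Indeed, the type of a Higgs bundle is at most that of the underlying bundle. Conversely, let the Higgs type be $\le\theta$. For each simple $\a$, either $\a(\theta-\nu)\ge0$, or the corresponding maximal parabolic reduction is preserved by the Higgs field and $\a^\vee$ has nonnegative coefficient in $\theta-\nu$. As inverses of Cartan matrices have nonnegative entries, $\nu\le\theta$.

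Let $\cF$ be a coherent sheaf on $\cM^\circ$. The weights of its local cohomology along each of the finitely many unstable strata are bounded above. The quantization theorem \cite[Prop. 2.1.3]{HL20} and Serre vanishing give
\begin{equation}\label{QR}
R\Gamma(\cM^\circ,\Theta^k\ot\cF)=R\Gamma(\cM^{ss},\Theta^k\ot\cF)=H^0(\cM^{ss},\Theta^k\ot\cF)\qquad(k\gg0).
\end{equation}
This is a finite $\cO(\cA)$-module. Closed points of $\cM^{ss}$ have reductive stabilizers, which embed in $G$. So for a suitable $E$ and all large $k$, the sheaf $\cF|_{\cM^{ss}}$ is a quotient of a finite sum of copies of $\Theta^{-k}\ot E_o$.

\subsection{Duality}\label{ss:dual}
Suppose the cameral curve $\widetilde X_a$ is smooth. Then $\cM_a$ is a torsor under a $Z(G)$-gerbe over an abelian variety. The fiber $\dM_a$ is a group scheme whose origin is the Kostant Higgs bundle.

Let $\tilde x\in\widetilde X_a$ be an unramified point over $x$, and let $\nu\in X^*(T)=X_*(\dT)$. Modifying the Kostant bundle by $\nu$ at $\tilde x$ gives a point $\mathrm{AJ}(\tilde x,\nu)\in\dM_a$. These points generate $\dM_a$, because the norm map from $\dT$-bundles on $\widetilde X_a$ is onto. On the other side, $\tilde x$ reduces the fiber at $x$ of a point of $\cM_a$ to $T$, so $\nu$ defines a line bundle $\cO(\tilde x,\nu)$ on $\cM_a$.

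The duality theorem (\cite{DP}; \cite[Theorem 1.2.1]{CZ} for general $L$) identifies $\dM_a$ with the group of translation invariant line bundles on $\cM_a$, in families, and sends $\mathrm{AJ}(\tilde x,\nu)$ to $\cO(\tilde x,\nu)$.

\section{Finiteness of the automorphic category}\label{s:fin}

In this section we show that the automorphic category behaves like a quantization of the semistable locus.

\subsection{The category}
Let $\cC$ be the DG category of weakly $G_D$-equivariant $D$-modules on $\Bun_G(D)$. Write $\Bun^\circ=[Z/H]$, where $H=G_{D'}$ for a large $D'\ge D$ and $Z$ is smooth and quasi-projective. Over $\Bun^\circ$, objects of $\cC$ are strongly $H$-equivariant modules over
\[\cR=\cD_Z\ot U(\frg_D).\]
The center of $U(\frg_D)$ is $\cO(\frc_D)$. It acts on the Verma module of highest weight $\l-\rho_D$ by evaluation at $\chi(\l)$, where $\rho_D=(m_x\rho\,dt/t)_x$ (see \cite{Ge}).

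Let $\cC_\h$ be the version of $\cC$ over the Rees algebra $\cR_\h$ of the order filtration. It is linear over $\frc_D\times\AA^1$, and its fiber at $\h=0$ is $\QCoh(\cM)$. Subscripts will denote base change. A coherent module $M$ has a characteristic variety $\Ch(M)\subset\cM$.

For a vector bundle $\cG$ on $\Bun^\circ$, let $\ind\cG$ be the module induced from $\cG\ot\omega_{\Bun_G}^{-1/2}$. By Lemma \ref{l:H}(1) it lies in the heart and is flat over $\frc_D\times\AA^1$. We absorb the half twist in the identification at $\h=0$, so that $\ind\cG$ reduces to the pullback of $\cG$. These objects are compact generators over $\Bun^\circ$. Put
\[\Gamma_{k,E}(M)=R\Hom(\ind(\Theta^{-k}\ot E_o),M),\]
computed over $\Bun^\circ$.

\begin{lemma}\label{l:BB}
There is a t-exact equivalence $\cD(\l)\cong\cC_{\chi(\l)}$, compatible with Hecke functors over $X-D$.
\end{lemma}
\begin{proof}
Twisting by a line bundle replaces $\l$ by $\l-\rho_D$. It suffices to show that global sections identify $(\l-\rho_D)$-twisted $D$-modules on $G_D/B_D$ with $U(\frg_D)$-modules of central character $\chi(\l)$. We may assume $D=mx$. For $m=1$ this is the Beilinson--Bernstein theorem.

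For $m\ge2$, give an operator of order $i$ and loop weight $j$ the degree $(m-1)i-j$, so that $t^j\frg$ has degree $m-1-j$. This defines a nonnegative filtration on the direct image to $G/B$ of the sheaf of twisted differential operators. The associated graded is the sheaf of functions on the cotangent bundle twisted by the leading term $\l_{\rm top}$. The moment map identifies this bundle with the coadjoint orbit $G_D/T_D$ of $\l_{\rm top}$. The orbit is affine, and it is the scheme-theoretic fiber of $\frg_D^*\to\frc_D$. Using good filtrations, global sections are exact and faithful, and the global operators form the central reduction of $U(\frg_D)$.
\end{proof}

\subsection{Unstable modules}

\begin{lemma}\label{l:uns}
Let $M$ be a coherent module over $\Bun^\circ$ with central character $\chi(\l')$, where $\l'$ is generic. If $\Ch(M)$ does not meet $\cM^{ss}$, then $M=0$.
\end{lemma}
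\begin{proof}
Suppose $M\ne0$. Choose a stratum meeting $\Ch(M)$ in a nonempty open subset, and a point of the intersection. As $\Ch(M)$ is closed, we may replace this point by its associated graded. It is then induced from the centralizer $G_\b$ of a cocharacter $\b\ne0$ of $T$. The connected center $C$ of $G_\b$ fixes a lift of it to $T^*Z\times\frg_D^*$.

We work in the formal neighborhood of this lift, with signs such that the functions of positive $\b$-weight cut out the attracting locus. By the definition of a $\Theta$-stratum, the repelling subgroup $H^-\subset H$ acts freely, and the stratum is the product of $H^-$ with a subscheme of the attracting locus. Choose $C$-eigenfunctions $q_i$ of positive weight which restrict to coordinates on the $H^-$-orbit. Let $p_i$ be the dual components of the moment map.

Let $\widehat\cR$ and $\widehat M$ be the completions of $\cR_\h$ and of a Rees module of $M$. We apply the equivariant formal Darboux--Weinstein theorem. After changing $p_i,q_i$ by higher order terms, they generate a formal Weyl algebra $\WW$, and $\widehat\cR=\WW\widehat\ot\cR'$. By $H^-$-equivariance the $q_i$ form a regular sequence on $\widehat M/\h$. So $M'=\widehat M/\sum q_i\widehat M$ is a nonzero $\cR'$-module without $\h$-torsion. Since $M'/\h$ is supported on the attracting locus, the $\b$-weights of $M'$ are bounded above. The same holds for the $\widehat\cR$-module
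\[M''=\Big(\WW/\sum\WW q_i\Big)\widehat\ot M'.\]
Let $v\in M''$ be a $C$-eigenvector of top weight, and invert $\h$. Every element of positive weight kills $v$.

For $\gamma\in X_*(C)$, let $\theta_\gamma\in\cR$ be the sum of its vector field on $Z$ and its image in $U(\frg_D)$. By strong equivariance, $\theta_\gamma$ acts by integers on the $C$-eigenvectors of $\widehat M$. It is the sum of an element of $\h^{-1}\cR'$ and an integral combination of the $q_ip_i/\h$, so it also acts on $v$ by an integer. In linearizing coordinates the vector field is an integral combination of terms $u\partial_u$, with $u$ of nonzero $\b$-weight. One of $u,\partial_u$ kills $v$, so each term acts by $0$ or $-1$. Therefore $\gamma\in U(\frg_D)$ acts on $v$ by an integer.

But $v$ is killed by the nilradical of the parabolic of $\frg_D$ defined by $\b$. By the Harish-Chandra homomorphism for this parabolic, $\mathrm{Lie}\,C$ acts on $v$ by some $\sum w_x\res\l'_x$, up to an integral character. This contradicts Definition \ref{d:gen}(2).
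\end{proof}

Applying the lemma to larger $\theta$, we see that over a good base no nonzero object is supported outside $\Bun^\circ$. So restriction to $\Bun^\circ$ is an equivalence.

\subsection{Coherence}
Put $A=\cO(\cA)[\h]$. In the next statement $M$ is a graded coherent module in $\cC_\h$ over $\Bun^\circ$, without $\h$-torsion. We call it a \emph{Hitchin module} if it has a graded action of $A$ which extends that of $\cO(\frc_D)[\h]$ and reduces modulo $\h$ to the action through the Hitchin map. We allow extension of scalars to a field or to a smooth parameter variety.

\begin{prop}\label{p:fin}
\begin{enumerate}
\item For fixed $E$ and $k\gg0$, the complex $\Gamma_{k,E}(M)$ lies in degree $0$. It is finite over $A$ if $M$ is a Hitchin module.
\item Over a good base, the objects $\ind(\Theta^{-k}\ot E_o)$ with $k\ge k_0(E)$ generate, for any function $k_0$.
\item After localization at a good point, $R\Hom(\ind\cG,M)$ lies in degrees $[0,n]$ for every vector bundle $\cG$. Its cohomology is finite over the localization of $A$ if $M$ is a Hitchin module.
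\end{enumerate}
\end{prop}
\begin{proof}
Part (1) follows from \eqref{QR} and the graded Nakayama lemma, which also show that $\Gamma_{k,E}(M)\to\Gamma_{k,E}(M/\h)$ is onto. By \S\ref{ss:stab}, every such $M$ receives a map from a finite sum of copies of $\ind(\Theta^{-k}\ot E_o)$ which is onto modulo $\h$ over $\cM^{ss}$. Here $k$ may be taken arbitrarily large.

Apply this to $\ind\cG$ and then to successive kernels. We get a complex $I_\bullet\to\ind\cG$ whose reduction modulo $\h$ is a resolution over $\cM^{ss}$. Its cohomology modules have unstable characteristic varieties. Their derived fibers at good points vanish: by Lemma \ref{l:uns} if $\h\ne0$, and because all Higgs bundles over that point are stable if $\h=0$. So $I_\bullet$ is a resolution over any good base, which proves (2).

For (3), choose the $k$ so large that \eqref{QR} and (1) apply to each $\Hom(I_j,M)$. The reduction of $\Hom(I_\bullet,M)$ modulo $\h$ computes $R\Gamma(\cM^{ss},\cG^*\ot M/\h)$. This lies in degrees $[0,n]$, since the fibers of the good moduli space have dimension $n$. Now use the graded Nakayama lemma again.
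\end{proof}

\subsubsection{Families}\label{sss:H}
Let $U$ be a good scheme. A \emph{family} over $U$ is a $U$-flat coherent module in $\cC_U$. A family $M'$ is \emph{proper} if $R\Hom(\ind\cG,M')$ is perfect over $U$ for all $\cG$.

Let $M,M'$ be families with $M'$ proper. Resolve $M$ by induced modules, apply $R\Hom(-,M')$ and dualize. This gives a complex $\sH(M,M')$ on $U$ in degrees $\le0$, with coherent cohomology, such that
\[R\Hom(\sH(M,M'),\cF)=R\Hom(M,M'\ot\cF).\]
It commutes with base change. Its fiber at $u$ is dual to $R\Hom(M_u,M'_u)$.

\section{Opers with apparent singularities}

This section recalls the eigensheaves attached to opers and proves their first properties.

\subsection{The schemes $Y$}
An \emph{oper structure} on a connection with poles bounded by $D$ is a $\dB$-reduction for which $\nabla$ takes values in $\dg_{\ge-1}\ot L$, and whose components $\phi_\a$ in $\dg_{-1}\ot L$ are all nonzero.

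Let $\um=(\mu_1,\dots,\mu_N)$ be nonzero dominant weights of $G$, and put $d=\prod\dim V^{\mu_i}$. Let $X^N_\circ$ be the space of tuples $\ux$ of distinct points of $X-D$. Let $Y=Y(\um)$ classify a point $\ux\in X^N_\circ$ and a connection with an oper structure such that
\[\mathrm{div}\,\phi_\a=\sum_i\langle\a,\mu_i\rangle x_i.\]
Write $\s(y)$ for the connection underlying $y$.

In Drinfeld--Sokolov form, relative to a base oper with nilpotent polar part, $y$ is given by sections $q_j$ of $L^{d_j}(d_j\sum x_i)$. The coefficient of $t^{-d_j}$ at $x_i$ is fixed by $\mu_i$. Give the coefficient of $t^{b-d_j}$ the degree $b$. The $\ell$ remaining polar coefficients at $x_i$ have degrees $\langle\a,\rho\rangle$, for $\a>0$. They and the Taylor coefficients satisfy $\ell$ homogeneous equations of degrees $\langle\a,\mu_i+\rho\rangle$, and these equations define $Y$ \cite[\S2.9]{FG06}. When the Taylor coefficients are set to zero, the equations form a regular sequence \cite[Theorem 1]{FFR}.

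Fix an auxiliary point $z\in X-D$, which we may change at will, and restrict to $x_i\ne z$. The restriction $q|_D$ and $n$ suitable Taylor coefficients of $q$ at $z$ are coordinates on $\cA$. They define a map
\[Y\to S=\cA\times(X-z)^N.\]
Give the coordinates on $\cA$ the degrees $d_j$, and homogenize the equations with a variable $\h$ of degree $1$. This defines a scheme $Y_\h$ of $\h$-opers. In it, the coefficient of $t^{-b}$ in $q_j$ at $x_i$ is divisible by $\h^b$. The fiber of $Y_\h$ over the origin of $\cA\times\AA^1$ is the complete intersection above. By the Weyl dimension formula, $Y_\h$ is therefore finite flat of degree $d$ over the part of $S\times\AA^1$ above $X^N_\circ$.

\subsection{The modules $P$}\label{ss:P}
Consider the family over $X^N$, collisions included,
\[P=\ind\Big(\bigotimes_iV^{\mu_i}_{x_i}\Big).\]
It is the critical level localization of Weyl modules at the $x_i$ and of the module induced from $U(\frg_D)$ along $D$. We use the following facts.

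\begin{enumerate}
\item[(P1)] Functions on opers on the formal disc at $z$ act on $P$, with the Hitchin Hamiltonians as symbols. The image is a quotient of the algebra of functions on opers on $X-D-\ux$. Over this open set $P$ is a Hecke eigensheaf, linearly over that algebra, with the universal oper as eigenvalue. See \cite[\S\S3.3, 5.2--5.4]{BD}, and \cite[\S1]{Zh} for level structures.

\item[(P2)] Over $X^N_\circ$ the action factors through $\cO(Y)$ \cite{FG10}. The subalgebra $\cO(\frc_D)$ acts as the center of $U(\frg_D)$. For reduced $D$ this is the compatibility with the Harish-Chandra isomorphism \cite{FG06}. In general, the coefficients of $q|_D$ involve no creation operators for degree reasons, so they act by central elements of $U(\frg_D)$. Their values on Verma modules are found by letting simple poles merge, since these modules are flat over the space of divisors.

\item[(P3)] A polar coefficient of degree $b$ at $x_i$ acts with order at most $b$. Indeed it involves at most $b$ creation operators, with equality only if all lie in $t^{-1}\frg$. By the construction in \cite{FFT}, the symbols generate the action on $V^{\mu_i}$ of the quantum shift of argument algebra of $\xi=\varphi(x_i)$, where $\varphi$ is the Higgs field. The symbol of the coefficient of $t^{-1}$ in $q_j$ is $\pm d\chi_j(\xi)$, with a universal sign. For $\xi$ in a dense open cone of regular semisimple elements, this algebra has simple spectrum \cite[Theorem A]{FFR}.
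\end{enumerate}

By (P1), the Rees module of $P$ is a Hitchin module. It is flat over $S\times\AA^1$ by Lemma \ref{l:H}(1). By (P2) and (P3), it is a module over $\cO(Y_\h)$ above $X^N_\circ$. We write $K$ for $P$ regarded as an object over $Y_\h$ or $Y$.

\begin{defn}
A point of $Y_\h$ is \emph{classical} if $\h=0$, its image $a$ in $\cA$ is the generic point, and each $a(x_i)$ lies in the image of the cone in (P3).
\end{defn}

Over such $(a,\ux)$ the fiber of $Y_\h$ has length $d$, and its algebra acts on $\bigotimes V^{\mu_i}$ with $d$ distinct characters. So $Y_\h$ is \'etale over $S\times\AA^1$ at classical points. Each eigenline lies in a weight space, say of weight $(\nu_i)$. Near the corresponding point,
\begin{equation}\label{Kcl}
K/\h\cong\bigotimes_i\cO(\tilde x_i,\nu_i)
\end{equation}
as a family of line bundles on Hitchin fibers. Every component of $Y_\h$ contains a classical point. Hence $Y\to S$ is generically \'etale, and $K$ is nonzero at every generic point of $Y$.

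From now on $Y$ and $S$, without the subscript $\h$ or the factor $\AA^1$, are base changed to $\Lambda$. Let $Y^\sm$ be the smooth locus of $\s:Y\to\cL$.

\begin{lemma}\label{l:amp}
$K$ is a proper family over $Y^\sm$, and over the local scheme of a classical point. Let $M$ be a geometric fiber of $P$ over $S$, or of $K$ over $Y^\sm$. Then $\Ext^i(M,M')=0$ for $i>2n$ and every coherent $M'$ with the same central character.
\end{lemma}
\begin{proof}
Let $y$ be a regular point of $Y$ over $s\in S$. The finite length module $\cO_{Y,y}\ot k(s)$ has no higher Tor with $P$, since $P$ is flat over $S$. It contains $k(y)$, so the top nonzero Tor of $P$ with $k(y)$ is in degree $0$. Thus $K$ is flat over the regular locus. The same applies at classical points. Properness is Proposition \ref{p:fin}(3).

A fiber of $P$ over $S$ has a Koszul resolution of length $n$ by induced modules, so Proposition \ref{p:fin}(3) gives the bound. The fiber of $Y^\sm$ over a point of $\Lambda$ is smooth of dimension $N+n$. So over an affine open subset $U\subset X^N_\circ$, the module $K_y$ has a resolution of length $N+n$ by summands of finite sums of copies of $P$. The $\cO(U)$-linear $\Ext$ from $K_y$ to $M'$, placed at $\ux$, therefore vanishes above degree $N+2n$. It equals $\Ext^\bullet(K_y,M')$ tensored with an exterior algebra on $N$ generators.
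\end{proof}

\subsection{Orthogonality and limits}

\begin{lemma}\label{l:orth}
Let $M,M'$ be Hecke eigen-complexes over a dense open subset of $X$, with eigenvalues $\s,\s'$, over an algebraically closed field. If some $\Ext^i(M,M')$ is nonzero and finite-dimensional, then $\s\cong\s'$ on that subset.
\end{lemma}
\begin{proof}
Call this group $Q$. The Hecke functor of $V\in\mathrm{Rep}(\dG)$ and the K\"unneth formula give an element of $\Hom_\nabla(V_\s,V_{\s'})\ot\End Q$. These elements are natural and multiplicative in $V$. So they define an action on $Q$ of the commutative algebra of functions on $\mathrm{Isom}(\s_x,\s'_x)$. A common eigenvector gives a horizontal tensor isomorphism.
\end{proof}

\begin{lemma}\label{l:ext}
Let $R$ be a discrete valuation ring. Consider either an $R$-point of $Y_\h$ with $\h\ne0$ in $R$, or an $R$-point of $S$ whose generic point is lifted to $Y$. Then the underlying $\h$-connection extends to an $R$-point of $\cL_\h$.
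\end{lemma}
\begin{proof}
The Taylor coefficients of $q$ at $z$ lie in $R$. This is clear in the first case. In the second, they are integral over $\cO(S)$: the reduced ring $\cO(Y)$ acts faithfully on $P$, and $\End P$ is finite over $\cO(S)$ by Proposition \ref{p:fin}(3). So the oper is defined on $X_R-\bigcup x_i$. Gluing it to the generic fiber gives a bundle with $\h$-connection outside finitely many closed points of the regular surface $X_R$. Both extend across these points.
\end{proof}

\section{A smooth cover by opers}\label{s:cover}

\subsection{The statement}

\begin{prop}\label{p:cover}
Let $\s$ be a geometric point of $\cL$ and let $x_0\in X-D$. For some $\um$ there is a point of $Y(\um)^\sm$ over $\s$, defined over an extension field, with all $x_i\ne x_0$.
\end{prop}

The rest of this section is the proof. We write $\CC$ for the algebraically closed ground field. Since $\s$ is irreducible, it has an oper structure \cite[Cor. 1.1]{Ar16}. Let $N_0$ be the total number of zeros of the $\phi_\a$, with multiplicity; some may lie on $D$. Let $\Sigma$ be the union of these zeros and $D$. Fix $w\notin\Sigma\cup\{x_0\}$. We will deform the oper structure, keeping $\s$ fixed, so that many new zeros emerge from $w$.

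\subsection{Local coordinates}\label{ss:loc}
On the formal disc at $x$, choose a frame in which $\nabla=d+\l'$, where $\l'$ is diagonal and $\l'=0$ if $x\notin D$. Using $W$, we can arrange that the reduction lies in the big cell. Nearby reductions are then maps $u$ to $\dN^-$, and the oper condition reads
\[u^{-1}\nabla u=d+\l'+\sum_\a\phi_\a f_\a.\]
For each root $\a$, the operator $d+\a(\l'):\cO\to L$ is onto on the formal disc. Solving by height, we see that any deformation of the $\phi_\a$ comes from a deformation of $u$. So local deformations are unobstructed.

At $w$ we allow $u$ to have poles, subject to the $\phi_\a$ having poles of order at most $e$. Replacing $u$ by $\exp(\xi)u$ changes $u^{-1}du$ by $\Ad(u^{-1})d\xi$ to first order. So a variation $\epsilon$ of $u^{-1}du$ can be realized if and only if $\res\Ad(u)\epsilon=0$ in $\dn^-$. The $\phi_\a$ are units at $w$, and bracketing with a principal nilpotent maps $\dg_{-j}$ onto $\dg_{-j-1}$. Hence the Taylor coefficients of the $\Ad(u)f_\a$ span $\dn^-$. For $e\gg0$, any residue can therefore be cancelled by changing the polar parts of the $\phi_\a$. So this local problem is unobstructed too, and its tangent space contains the regular one with codimension $re-\ell$.

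\subsection{The global problem}
Consider deformations over Artinian rings of the oper structure on $X-w$, with the above condition at $w$. The linearized oper condition is the operator
\[\partial:\dg/\db\to(\dg/\dg_{\ge-1})\ot L\]
between associated bundles. On the affine curve $X'=X-\Sigma-w$ we can solve $\partial\xi=\eta$ algebraically, starting from the lowest height. So $\partial$ has a right inverse there, and its kernel is identified by differential operators with the sections of a vector bundle $\cT$ of rank $r$. The same holds on punctured discs. Extend $\cT$ to $X$.

Deformations over $X'$ are thus unobstructed. For $x\in\Sigma\cup\{w\}$, let $F_x$ be the local field and $\cT_x\subset\cT(F_x)$ the tangent space of the local problem. The global tangent space $\mathsf T$ is the kernel of
\[\cT(X')\to\bigoplus_x\cT(F_x)/\cT_x,\]
and the obstructions to gluing lie in its cokernel. Each $\cT_x$ contains a lattice, and $\cT_w$ contains any given lattice once $e$ is large. By Serre vanishing the cokernel is zero for $e\gg0$. This remains true if we replace $e$ by $e-1$ and require $\delta\phi_\a(x)=0$ for $x\in\Sigma$.

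Hence the global problem is unobstructed. Moreover, we can prescribe the values $\delta\phi_\a(x)$ for $x\in\Sigma$, and the coefficients of $t^{-e}$ in $\delta\phi_\a$ at $w$. Without poles at $w$, the index is
\[\chi(\dg/\db)-\chi((\dg/\dg_{\ge-1})\ot L)=N_0-r\deg L+r(1-g)-(\ell-r)\deg L=N_0-n,\]
where $\chi$ here denotes Euler characteristic. Therefore
\begin{equation}\label{dimT}
\dim\mathsf T=N_0-n+re-\ell.
\end{equation}

\subsection{The deformed oper}
Take $e\ge3$ large, prescribe general values as above, and extend the tangent vector to a deformation over $\CC\tl s$. At $w$, a coordinate of $u$ of height $j$ is an iterated integral, so its pole has order at most $j(e-1)$. As the poles are bounded, the deformation algebraizes to an oper structure on $\s$ over $\overline{\CC\lr s}$.

At a zero $x\in\Sigma$ of $\phi_\a$, the deformed $\phi_\a$ is an Eisenstein series in $t$: its constant term is $\gamma s+O(s^2)$ with $\gamma$ general. The same is true of $t^e\phi_\a$ at $w$. So these zeros are simple and nonconstant, and they are distinct for distinct $\a$. In particular they avoid $D$ and $x_0$. There are $N_0+re$ of them.

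To describe the structure at $w$ itself, let $\tau\in\dT\lr t$ multiply each $f_\a$ by $t^{1-e}$. Then $u=\tau u_1\tau^{-1}$, where $u_1$ is regular and $u_1(0)$ is the exponential of a principal nilpotent in $\dg_{-1}$. A computation in the principal $\mathrm{SL}_2$ puts $u_1(0)$ in $\dB w_0\dB$. So $u_1\dB=u_2w_0\dB$ with $u_2\in\dN\tl t$, and
\[u\dB=(\tau u_2\tau^{-1})w_0\dB.\]
Thus the flag at $w$ is $w_0\dB$, and each $\phi_\a$ of the extended reduction vanishes to order $e-2$. We obtain a point $y\in Y(\um)$ over $\s$, with $N=N_0+re+1$.

\subsection{The tangent space}
Consider a tangent vector at $y$ to the fiber of $Y\to\cL$. Impose the $1+\ell$ conditions that it fixes $w$ and the flag at $w$. The deformed $\phi_\a$ are divisible by $t^{e-2}$, so the deformed reduction still has the form $(\tau u_2\tau^{-1})w_0\dB$ with $u_2$ regular. Reversing the computation above, $u=\tau u_1\tau^{-1}$ with $u_1$ regular. So in the frame $u$ the $\delta\phi_\a$ have poles of order at most $e$.

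Such vectors lie in the kernel of the linear map which defines $\mathsf T$, now formed over $\CC\tl s$. Extending $\dg/\db$ across $w$ by the frame $u$ and bounding poles, this is a map of finite free $\CC\tl s$-modules. Its generic kernel has dimension at most $\dim\mathsf T$. By \eqref{dimT}, the tangent space of the fiber at $y$ has dimension at most $N-n$.

Now $Y$ is flat over $\Lambda$ of relative dimension $N+n$, while $\cL$ is smooth of relative dimension $2n$. So $Y\to\cL$ is smooth at $y$. This proves Proposition \ref{p:cover}.

\section{The classical limit}\label{s:lim}

In this section we prove multiplicity one at generic points, and simplicity in codimension one.

\subsection{The Abel--Jacobi map}

\begin{lemma}\label{l:AJ}
Near a classical point, $\s$ extends to a morphism $Y_\h\to\cL_\h$. On $\h=0$ it is $\pm\sum\mathrm{AJ}(\tilde x_i,\nu_i)$, with $\nu_i$ as in \eqref{Kcl} and a universal sign.
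\end{lemma}
\begin{proof}
Over the local scheme of the point, the closure of the graph of $\s$ is proper by Lemmas \ref{l:L} and \ref{l:ext}. Its points over $\h=0$ are modifications of the Kostant bundle at $\ux$. These form a countable set and have no automorphisms. So the closure is finite and birational over a regular scheme, hence is the graph of a morphism. On $\h=0$ this morphism is $\sum\mathrm{AJ}(\tilde x_i,\nu_i')$ for some $\nu'_i$.

We compute $\nu_i'$ over $R=\kappa\tl\h$, at a geometric generic point of $\h=0$. On the disc at $x_i$, the extended connection can be diagonalized as $\h d+\eta$ with $\eta$ regular. Over the $\h$-adic completion of $R\lr t$, the oper can be diagonalized as $\h d+\eta'$, by a gauge transformation which is regular modulo $\h$. The two diagonalizations differ by a $\dT$-valued function whose reduction has order $\pm\nu'_i$. So $\res\eta'=\pm\h\nu'_i$.

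On the other hand, modulo $\h^2$ the polar part of $q_j$ is $\pm\h\,d\chi_j(\xi)(\nu_i)/t$, by (P3). To first order in $\h$, this gives $\res\eta'\equiv\pm\h\nu_i$. None of the signs depends on the point.
\end{proof}

\subsection{Multiplicity one}
Let $Y,Y'$ be attached to two tuples of weights, with families $K,K'$.

\begin{lemma}\label{l:key}
Let $y\in Y_\h$ and $y'\in Y'_\h$ be classical, with $Y'_\h\to\cL_\h$ smooth at $y'$. Let $\zeta$ be a point over $(y,y')$ of $F=Y_\h\times_{\cL_\h}Y'_\h$. Then, locally at $\zeta$, we have $\sH(K,K')\cong\cO_F$ on $Y_\h\times_{\frc_D\times\AA^1}Y'_\h$, and $K\cong K'$ on $F$.
\end{lemma}
\begin{proof}
Near $\zeta$, $F$ is a regular closed subscheme of codimension $2n$, by Lemma \ref{l:L}. By \eqref{Kcl}, Lemma \ref{l:AJ} and \S\ref{ss:dual}, the reductions of $K$ and $K'$ modulo $\h$ are locally pullbacks of the Poincar\'e family. For that family, Mukai's theorem says that $\sH$ is the structure sheaf of the diagonal of $\dM$. The pullback is transversal, so $\sH(K,K')/\h\cong\cO_F/\h$.

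Hence $\sH(K,K')$ is the structure sheaf of a regular subscheme $F'$ of codimension $2n$, flat over $\h$. By (P1) and Lemmas \ref{l:orth} and \ref{l:L}, the points of $F'$ with $\h\ne0$ lie in $F$. So $F'=F$.

The generator of $\sH(K,K')$ gives a map $K\to K'$ over $F$. At $\zeta$ it is a nonzero map between isomorphic line bundles, hence an isomorphism. Apply Nakayama's lemma to each $R\Hom(\ind\cG,-)$ to conclude.
\end{proof}

\begin{prop}\label{p:one}
\begin{enumerate}
\item At every generic point of $Y^\sm\times_\cL Y'^{\sm}$ we have $K\cong K'$, and the complex $\sH(K,K')$ on $Y^\sm\times_\Lambda Y'^{\sm}$ is a sheaf of length one there.
\item Let $y$ be any generic point of $Y$. Over an extension field there is a point $y'$ of some $Y'^{\sm}$ with $\s(y')\cong\s(y)$ and $K'_{y'}\cong K_y$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Take a component of the fiber product, and let $F$ be its product with the $\h$-line minus the origin. It dominates components of $Y_\h$, $Y'_\h$ and $\cL_\h$, with function fields $\Omega_Y$, $\Omega_{Y'}$ and $\Omega$. It suffices to find a point $\zeta$ as in Lemma \ref{l:key} in the closure of $F$.

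By scaling the connection, the closure of our component of $\cL_\h$ meets $\h=0$. By Lemma \ref{l:H}(1) it contains a generic point of $\dM$. This defines a discrete valuation $v_0$ of $\Omega$.

We claim the following. Let a discrete valuation of $\Omega_Y$ have a center on $\cL_\h$ over a good point, and choose $z$ away from the limits of the $x_i$. Then the Taylor coefficients of $q$ at $z$ are integral. Indeed, the Borel reduction extends over the generic point of the special fiber of the curve. No $\phi_\a$ vanishes there, because the limit is irreducible. So $q$ is integral at that point, and hence away from $D$ and the $x_i$.

Applied to valuations trivial on $\Omega(\ux)$, the claim shows that $\Omega_Y$ is algebraic over $\Omega(\ux)$. Choose a transcendence basis $\mathbf t$ of $\Omega_Y/\Omega$ consisting of functions of $\ux$, and similarly $\mathbf t'$. Extend $v_0$ to $\Omega(\mathbf t,\mathbf t')$ by the Gauss valuation, and then to a valuation $v$ of the function field of $F$.

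By the claim, $v$ has a center $(a,\ux,0)$ on $\cA\times X^N\times\AA^1$, with $a$ generic. The limit Higgs bundle is a modification of the Kostant bundle at $\ux$. Since the cameral curve is smooth, such modifications form a discrete set, so the limit is algebraic over $\CC(a,\ux)$. Therefore $\CC(a,\ux)$ has transcendence degree at least $\dim\dM+\#\mathbf t=\dim\cA+N$, and $(a,\ux)$ is generic. Thus $v$ is centered at a generic point of the divisor $\h=0$ in $Y_\h$. This point is classical and maps to a generic point of $\dM$, so $\s$ is smooth there. The same holds for $Y'$, and the center of $v$ is the required $\zeta$.

(2) The component of $Y_\h$ through $y$ contains a classical point $y_0$, over $a$. By \S\ref{ss:dual}, every component of $\dM_a$ is dominated by a map $(\tilde x_i)\mapsto\sum\mathrm{AJ}(\tilde x_i,\nu_i)$ with all $\nu_i\ne0$. Write $\s(y_0)$ as a sum of three values of such maps, at arguments any two of which are general and independent. Take the $\nu_i$ to be extremal weights of the representations defining $Y'$. By Lemma \ref{l:AJ} we get a classical point $y_0'$ over $\s(y_0)$ at which $\s$ is smooth. In Lemma \ref{l:key}, $F$ is then smooth over $Y_\h$, so $y$ lifts to $F$.
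\end{proof}

\subsection{Simplicity in codimension one}

\begin{lemma}\label{l:len}
If $s\in S$ has codimension at most $1$, the geometric fiber of $P$ at $s$ has length at most $d$.
\end{lemma}
\begin{proof}
Extend scalars to the residue field of the image $\ux$ of $s$ in $X^N$. Then $s$ is a prime of $\cO(\cA)$ of height at most $1$. A given strict chain of submodules is defined over a finite extension $\kappa$ of $k(s)$. Let $C$ be the normalization in $\kappa(\h)$ of the Rees algebra of $\cO(\cA)/s$. It is graded and finite over $A$.

Saturate the chain inside $P\ot_AC$. The successive quotients $M_j$ are Hitchin modules, torsion-free over $C$. By Proposition \ref{p:fin}(1),(2), for each $j$ some $\Gamma_{k,E}(M_j)$ is a finite $C$-module of positive rank. Let $R=\kappa'\tl\varpi$ be the completion of $C$ at a minimal prime of $\h$. It lies over a point $a\in\cA$ of codimension at most $1$. By Nakayama's lemma, each $\overline M_j=M_j\ot_CR/\varpi$ is nonzero. These sheaves are the graded pieces of a filtration of the rank $d$ bundle $\bigotimes V^{\mu_i}_{x_i}$ on $\cM_a$.

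The module $M_j\ot_CR/\h^2$ is coherent over $\cR_\h\ot\kappa'/\h^2$ and flat over $\kappa'[\h]/\h^2$. By Gabber's theorem \cite{Ga}, its support in $T^*Z\times\frg_D^*$ is coisotropic. By Lemma \ref{l:H}(2), the support lies in the product of $T^*Z$ with a regular coadjoint orbit. So it has at least half the dimension of this symplectic leaf, namely $\dim Z+\ell\deg D=n+\dim H$. Thus each $\overline M_j$ has positive rank on $\cM_a$. Since $\cM_a$ is irreducible and generically reduced, there are at most $d$ of them.
\end{proof}

\begin{cor}\label{c:simple}
Let $s\in S$ have codimension $1$. Let $R$ be a discrete valuation ring dominating $\cO_{S,s}$, with residue field $\overline{k(s)}$, over whose fraction field $Y$ splits into points $y_1,\dots,y_d$. Then every coherent $R$-lattice in $K_{y_j}$ has simple reduction. These $d$ reductions are the composition factors of the geometric fiber of $P$ at $s$.
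\end{cor}
\begin{proof}
The lattice $P_R\cap K_{y_j}$ has nonzero reduction, because for suitable $k,E$ its sections form a nonzero submodule of the finite $R$-module $\Gamma_{k,E}(P_R)$. By the Brauer--Nesbitt argument, two lattices in the same module have reductions with the same composition factors. Compare $P_R$ with a direct sum of lattices in the $K_{y_j}$, and apply Lemma \ref{l:len}.
\end{proof}

\section{Proof of the equivalence}\label{s:eq}

We first prove a twisted equivalence over $\Lambda$, and then remove the twist on the closed fiber.

\subsection{Descent}
By Proposition \ref{p:cover}, finitely many $Y^\sm$ form a smooth cover $U\to\cL$. On the regular scheme $U\times_\cL U$, the sheaf of homomorphisms $p_1^*K\to p_2^*K$ is the dual of a coherent sheaf, by \S\ref{sss:H}. It has rank one by Proposition \ref{p:one}(1), so it is a line bundle. In the same way, the endomorphisms of $K$ over any scheme smooth over $U$ are scalars.

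A local generator is nonzero on fibers over points of codimension $1$. Both projections of such a point have codimension at most $1$ in $U$. So the two fibers are simple by Lemma \ref{l:len} and Corollary \ref{c:simple}; they stay simple over extension fields, as their endomorphisms are scalars. The generator is therefore an isomorphism in codimension $1$. For $k\gg0$, its image under $\Gamma_{k,E}$ is a map of vector bundles, so that image is invertible everywhere. By Proposition \ref{p:fin}(2), the generator is an isomorphism.

Thus $K$ descends to a family $\cK$ on a $\Gm$-gerbe over $\cL$. Let $\delta\in H^2(\cL,\Gm)$ be the class of this gerbe. By Proposition \ref{p:one}(2),
\begin{equation}\label{gen}
K_y\cong\cK_{\s(y)}\quad\text{for every generic point $y$ of every $Y$.}
\end{equation}

We obtain a continuous functor $\Phi$ from twisted quasi-coherent sheaves on $\cL$ to $\cC_\Lambda$, given by $\Phi(\cF)=R\Gamma(\cL,\cK\ot\cF)$. Since $\cK$ is proper, $\Phi$ has a left adjoint $\Psi$, which is $\sH(-,\cK)$ on families. Both functors commute with base change over $\Lambda$.

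\subsection{Full faithfulness}
The functor $\Psi\Phi$ has kernel $\sH(p_1^*\cK,p_2^*\cK)$ on $\cL\times_\Lambda\cL$. This complex has Tor-amplitude $[-2n,0]$ by Lemma \ref{l:amp}. It is supported on the image of the diagonal $\Delta$ by Lemmas \ref{l:orth} and \ref{l:L}. So it is a Cohen--Macaulay sheaf of codimension $2n$.

The counit is the map from this sheaf to $\Delta_*\cO$ given by the identity of $\cK$. It is onto where stabilizers are trivial, and this covers the support outside codimension $2$. It is an isomorphism at generic points by Proposition \ref{p:one}(1). As $\Delta_*\cO$ is also Cohen--Macaulay, the counit is an isomorphism. So $\Phi$ is fully faithful.

\subsection{Essential surjectivity}
Fix $\um$ and consider the unit $\eta:P\to\Phi\Psi P$ over $S$.

\subsubsection{}
We first show that $\Psi P$ is a sheaf on $S\times_\Lambda\cL$, flat over $S$, whose support is proper and quasi-finite over $S$.

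Let $s$ be a geometric point of $S$. The algebra in (P1) is finite over $\cO(\cA)$, after base change to $\Lambda$, by Proposition \ref{p:fin}(3). So $P_s$ is built by extensions from eigen-complexes with finitely many eigenvalues. By Lemma \ref{l:orth}, $\Psi P_s$ has finite support. By Lemma \ref{l:amp} and the acyclicity lemma it is a sheaf. Hence $\Psi P$ is flat over $S$, with quasi-finite support.

By flatness, each component of the support dominates $S$. Its generic point is $\s(y)$ for a generic point $y$ of $Y$. By Lemma \ref{l:ext} and the valuative criterion, it is proper over $S$.

It follows that $\Gamma_{k,E}(\eta)$ is a map of vector bundles on $S$ for $k\gg0$.

\subsubsection{}
By \eqref{gen}, $\eta$ is an isomorphism at the generic point of $S$. Let $s$ have codimension $1$, and take $R$ complete as in Corollary \ref{c:simple}. Each $\s(y_j)$ extends to an $R$-point of $\cL$ by Lemma \ref{l:ext}. By \eqref{gen}, the pullback of $\cK$ to this point is a lattice in $K_{y_j}$. So the composition factors of the geometric fiber $P_s$ are fibers of $\cK$. These lie in the image of $\Phi$, and therefore $\eta$ is an isomorphism at $s$.

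Since $S$ is regular, $\Gamma_{k,E}(\eta)$ is invertible everywhere. By Proposition \ref{p:fin}(2), so is $\eta$.

\subsubsection{}
Varying $z$, we see that the unit is an isomorphism for $P$ over all of $X^N$. Twist by a line bundle and take cohomology along $X^N$. For $b\gg0$, the spaces $H^0(X,\mathrm{ad}\,\cE(b\cdot o))$ form a vector bundle $\cV$ on $\Bun^\circ$. We conclude that $\ind(\cV^{\ot j}\ot E_o)$ lies in the image of $\Phi$ for all $j$ and $E$.

Now $\det\cV=\Theta^{-1}$ is a direct summand of a tensor power of $\cV$. So the image contains the generators in Proposition \ref{p:fin}(2). It is closed under colimits, hence $\Phi$ is an equivalence.

\subsection{Removing the twist}

\begin{lemma}
The class $\delta$ vanishes on $\Loc(\l)$.
\end{lemma}
\begin{proof}
On a regular Deligne--Mumford stack, $H^2(-,\Gm)$ is torsion and injects into that of any dense open substack. It suffices to treat the geometric generic fiber of $\cL$. Indeed, $\delta$ then vanishes over a discrete valuation ring dominating $\Lambda$. So it vanishes on the closed fiber over an extension of $\CC$, and hence over $\CC$ by specialization.

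Let $\kappa=\CC(\frt_D^*)$, and restrict $\cL_\h$ to $R=\kappa[\h]_{(\h)}$, with the tautological polar part. Fix a topological type. The special fiber is irreducible by Lemma \ref{l:H}(1) and \S\ref{ss:dual}. Every component meets it, as in the proof of Proposition \ref{p:one}. So the total space is irreducible. Modifying by a cocharacter in the formal diagonal frame at a point of $D$, we may assume the topological type is trivial.

The polar part defines a $\dB$-reduction along $D$. Let $\cU$ be the locus without infinitesimal automorphisms in the neutral component of $\Bun_{\dG}(D)/\dB_D$. We check that $\cU$ is nonempty. This is standard for $g\ge2$. For $g=1$, take a general $\dT$-bundle and a general flag.

For $g=0$, semicontinuity reduces us to $D=3x$. Take the trivial bundle and the reduction $\exp(tf'+t^2f'')\dB$. Here $f'=\sum f_\b$ is the sum of negative root vectors over Kostant's cascade of strongly orthogonal roots, and $f''$ is the sum of the $f_\a$ over simple roots outside the cascade. As $f'$ has an open $\dB$-orbit in $\dg/\db$, the stabilizer of the $1$-jet consists of the elements $h+\sum c_\b e_\b$, where $e_\b$ is the root vector of $\b$ and $h\in\dt$ is killed by the cascade. The second order condition forces $c_\b=0$ and $h=0$.

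Shrink $\cU$ to be quasi-compact. Its preimage is a dense open substack, and is an affine bundle over $\cU\times\Spec R$. \'Etale cohomology with finite coefficients is homotopy invariant, and is unchanged by extending an algebraically closed field. So after a finite extension of $R$, the class $\delta$ agrees on the generic fiber of this open substack with the pullback of a class $\delta_0$ on $\cU$.

By Lemma \ref{l:key}, $\delta$ extends over the generic point of the special fiber. Its value there is the obstruction to a Poincar\'e bundle, which vanishes if $\cM_a$ has a rational point. To find one, take the Kostant Higgs bundle on $X-x$ for some $x\in D$, where $L$ has a square root. On the punctured disc at $x$ it is split regular semisimple, so it extends across $x$ in a diagonal frame. Hence $\delta_0$ vanishes on an affine bundle over $\cU$, and $\delta_0=0$.
\end{proof}

Restricting $\Phi$ to the closed point of $\Lambda$ and applying Lemma \ref{l:BB} proves Theorem \ref{th:main}(1).

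\subsection{The Hecke property}
By (P1), $K$ is a Hecke eigensheaf over the complement of the graphs of the $x_i$ in $U\times(X-D)$. By Proposition \ref{p:cover}, we may choose $U$ so that this open set covers $\cL\times(X-D)$. At a generic point of $U\times_\cL U$, the endomorphisms of $K$ are scalars. So the two pullbacks of the eigen-structure differ there by an automorphism of $\s$, which is trivial by Lemma \ref{l:L}. By flatness they agree everywhere. Thus the eigen-structure descends, which proves Theorem \ref{th:main}(2).

\begin{proof}[Proof of Corollary \ref{c:main}]
The $\cK_{\s,\tau}$ are the images under $\Phi$ of the simple sheaves supported at $\s$. This gives the first two assertions. Let $M$ be a coherent eigensheaf with eigenvalue $\s$. The complex $\Psi M$ has coherent cohomology, and it is supported at $\s$ by Lemma \ref{l:orth}. Since $\cK$ is flat, $\Phi$ is t-exact on such complexes. So $\Psi M$ is a sheaf of finite length, and $M=\Phi\Psi M$ is an iterated extension of the $\cK_{\s,\tau}$.
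\end{proof}

\end{document}
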